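# Bounded Patterns of Cofinalities in Elementary Substructures of Structures on $\aleph_\omega$

Claude

*Autonomous unpublished manuscript*

## 1. INTRODUCTION.

Fix $k<\omega$ and a function $f:\omega\setminus(k+1)\to k+1$, and put
$$S_f=\{x\subseteq\aleph_\omega : |x|\le\aleph_k \text{ and } \mathrm{cf}(x\cap\aleph_n)=\aleph_{f(n)}\text{ for all } n>k\}.$$
Baumgartner [B] asked when $S_f$ is stationary. Foreman and Magidor [FM] refined the question by prescribing a stationary set in each cardinal.

Let $\nu$ be an infinite cardinal and $\mathfrak a$ a set of regular cardinals above $\nu$. A *system over $\nu$* is a sequence $\langle S_\theta:\theta\in\mathfrak a\rangle$ in which $S_\theta\subseteq\theta$ is stationary and consists of ordinals of one infinite cofinality $\mu_\theta\le\nu$. Call it *mutually stationary* if for every regular $\chi>\sup(\mathfrak a\cup\{\nu\})$, every well-ordering $\triangleleft$ of $H(\chi)$ and every $p\in H(\chi)$ there is $X\prec\langle H(\chi),\in,\triangleleft\rangle$ with
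$$p\in X,\qquad |X|=\nu\subseteq X,\qquad \sup(X\cap\theta)\in S_\theta\ \text{ for all }\theta\in\mathfrak a .$$
Any stationary set of limit ordinals of cofinality at most $\nu$ in $\theta$ has a stationary subset of one cofinality, so that requirement costs nothing.

Liu and Shelah [LS] gave the first stationary $S_f$ in which more than two values occur infinitely often. Their Theorem 3.1 needs $f$ to be constant on the pieces of a partition supplied by pcf theory. Their Theorem 4.2 needs $f$ to be constant outside a set with no two consecutive members.

Countable systems of cofinality $\omega$ are mutually stationary in ZFC, while the analogue for $\omega_1$ fails in $L$ [FM]. From infinitely many supercompact cardinals, Shelah obtained all $f$ with values in $\{0,k\}$ (see [CFM, §6]). Ben-Neria [BN] extended this to arbitrary stationary sets of cofinalities $\omega$ and $\omega_k$. Adolf and Ben-Neria [ABN], from weaker hypotheses, allowed arbitrary bounded cofinalities on finite blocks of cardinals, leaving out cardinals between the blocks. They also treated the cardinals $\aleph_{\omega\cdot n+1}$.

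For $k<l$, the stationarity of all $S_f$ with values in $\{k,l\}$ implies that $0^\P$ exists [ACW], [A]. As far as I know, its consistency was open whenever $k>0$. Recently Fernandes [F] proved that $\aleph_\omega$ can be Rowbottom, so some unbounded patterns of cofinalities can occur too.

We remove all restrictions on bounded patterns, at the large cardinal cost of the theorems of Shelah and Ben-Neria. The main results are these.

**Theorem 4.1.** *If there are infinitely many supercompact cardinals, then in a forcing extension GCH holds below $\aleph_\omega$ and, for every $k$, every system $\langle S_{\aleph_n}:k<n<\omega\rangle$ over $\aleph_k$ is mutually stationary. In particular every $S_f$ is stationary.*

**Theorem 4.2.** *If there is a proper class of supercompact cardinals, then in a class forcing extension every countable system that uses finitely many cofinalities is mutually stationary.*

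Both follow from a ZFC theorem about games on filters (Theorem 3.1). One would like to drop the words "countable" and "finitely many" from Theorem 4.2. Section 5 shows that large cardinals refute each of these strengthenings, and that the second one fails in our models:

**Theorem 5.1** (special cases). *In the models of Theorems 4.1 and 4.2, no $X\prec H(\chi)$ has $\mathrm{cf}(X\cap\aleph_{\omega+n})=\aleph_{2n}$ for all $n\ge1$. If there are infinitely many measurable cardinals, some countable system is not mutually stationary.*

**Theorem 5.2.** *If $\sigma$ carries two distinct normal measures, then some system of size $\sigma$ with two cofinalities is not mutually stationary.*

Section 5 also recalls why Theorem 4.1 fails when the constant bound $k$ is replaced by any unbounded function.

Our chain of end-extensions follows [BN]. Keeping one cofinality fixed at the cardinals that separate the free choices is the idea of [LS, Theorem 4.2], and blocks of cardinals appear in [ABN]. What we add is twofold. A solution for a whole block is treated as one point in the domain of a complete filter. And the closure under short sequences used in [BN] is replaced by a covering property that survives mixed cofinalities. The separating cardinals can then be as sparse as we like, so the pigeonhole principle provides them.

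## 2. PRELIMINARIES.

Write $\mathcal H=\langle H(\chi),\in,\triangleleft\rangle$, and write $\mathrm{cf}(x)$ for the cofinality of the order type of $x$. It suffices to verify mutual stationarity for all large $\chi$, since a witness can be intersected with a smaller $H(\chi)$. If $\nu\subseteq M\prec\mathcal H$, then every element of $M$ of size at most $\nu$ is a subset of $M$. Filters are proper. A forcing is $\kappa$-closed if descending sequences of length less than $\kappa$ have lower bounds.

The first lemma is standard. Its last clause is Baumgartner's (see [LS, Lemma 2.1]).

**Lemma 2.1.** *Let $M\prec\mathcal H$ and $B\subseteq Y\in M$. The Skolem hull of $M\cup B$ is*
$$M[B]=\{F(c):F\in M\text{ is a function and }c\in B^{<\omega}\cap\operatorname{dom}F\}.$$
*If $\theta\in M$ is regular and uncountable and $|Y|<\theta$, then $\sup(M[B]\cap\theta)=\sup(M\cap\theta)$.*

We also quote two theorems of Shelah.

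**Lemma 2.2** ([S1, 4.4]). *Let $\mu<\tau$ be regular. There are a sequence $\langle s_\alpha:\alpha<\tau^+\rangle$ and a club $C\subseteq\tau^+$ with the following property. Every $\delta\in C$ of cofinality $\mu$ has an increasing cofinal sequence $\langle\beta_i:i<\mu\rangle$ such that $\langle\beta_j:j\le i\rangle\in\{s_\alpha:\alpha<\delta\}$ for all $i<\mu$.*

**Lemma 2.3** ([S2, II, 2.1]). *Let $\lambda$ be singular of uncountable cofinality $\xi$, and let $\langle\lambda_\zeta:\zeta<\xi\rangle$ be an increasing continuous sequence of cardinals with limit $\lambda$. For some club $E\subseteq\xi$, the product $\prod_{\zeta\in E}\lambda_\zeta^+$ has a scale of length $\lambda^+$, that is, a sequence which is increasing and cofinal modulo bounded sets.*

The following game is a long version of the cut-and-choose game of [LS, Definition 4.1].

**Definition 2.1.** Let $\kappa$ be regular and uncountable, and let $D$ be a filter on $Y$. The game $G_\kappa(D)$ has $\kappa$ moves. At move $\eta$ the first player plays a function $F_\eta:Y\to\kappa$, and the second answers with $\alpha_\eta<\kappa$. The second player wins if for every $\xi<\kappa$ the set
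$$\{y\in Y:F_\eta(y)=\alpha_\eta\text{ for all }\eta<\xi\}$$
meets every member of $D$.

$W(\kappa)$ states that the second player has a winning strategy in $G_\kappa(D)$ for every $\kappa^+$-complete filter $D$. We call $\kappa$ a *separator* if $W(\kappa)$ holds and $\kappa$ is the successor of a regular cardinal.

**Definition 2.2.** A structure $M\prec\mathcal H$ is *$(\mu,\kappa)$-covered* if there is a $\subseteq$-increasing sequence $\langle K_i:i<\mu\rangle$ of sets of size less than $\kappa$ such that $M\subseteq\bigcup_iK_i$ and $\langle K_j:j\le i\rangle\in M$ for all $i<\mu$.

We do not require $K_i\subseteq M$. This leaves room for $M$ to have different cofinalities at the cardinals below $\kappa$.

## 3. AN APPLICATION OF GAMES ON FILTERS.

**Theorem 3.1.** *Let $\langle S_\theta:\theta\in\mathfrak a\rangle$ be a system over $\nu$, with $\mathfrak a$ countable. Assume that for every limit point $\lambda$ of $\mathfrak a$ there is a regular $\mu\le\nu$ such that*

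$(*)$ *for unboundedly many separators $\kappa<\lambda$, either $\kappa\notin\mathfrak a$ or $\mu_\kappa=\mu$.*

*Then the system is mutually stationary.*

**Remarks.**

1. If separators are unbounded in $\lambda$ and the $\mu_\theta$ take finitely many values, then $(*)$ holds for some $\mu$. So if $W(\aleph_n)$ holds for infinitely many $n$, every system on the $\aleph_n$'s is mutually stationary.
2. No cardinal arithmetic is assumed, and $\mathfrak a$ may contain successors of singular cardinals.

The proof rests on two lemmas.

**Lemma 3.1.** *Assume $W(\kappa)$ and $\mu<\kappa$. Let $D$ be a $\kappa^+$-complete filter on $Y$, and let $\chi>2^{|Y|+\kappa}$. If $M\prec\mathcal H$ is $(\mu,\kappa)$-covered and $\kappa,D\in M$, then there is $y\in\bigcap(D\cap M)$ with $M[\{y\}]\cap\kappa=M\cap\kappa$.*

**Proof.** Fix a covering sequence $\langle K_i:i<\mu\rangle$ and a winning strategy in $M$ for the second player. The first player plays against it in $\mu$ rounds. In round $i$ he lists, in the order $\triangleleft$, all functions $Y\to\kappa$ that belong to $K_i$. As $\kappa$ is regular, fewer than $\kappa$ moves are made in all, and $|M|<\kappa$. So $\bigcap(D\cap M)\in D$, and this set contains a point $y$ that agrees with all the answers.

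The play up to the end of round $i$ is definable from the strategy and $\langle K_j:j\le i\rangle$, so it belongs to $M$. If $F:Y\to\kappa$ is in $M$, then $F$ is played in some round. The answer to its first occurrence is therefore in $M$, and this answer is $F(y)$. By Lemma 2.1, every element of $M[\{y\}]\cap\kappa$ has this form. $\square$

**Lemma 3.2.** *Let $\nu\le\kappa<\kappa'=\tau^+$ be cardinals with $\tau>\nu$ regular, and let $\chi>2^{2^{\kappa'}}$. Let $\vec S=\langle S_\theta:\theta\in\mathfrak b\cup\{\kappa'\}\rangle$ be a system over $\nu$, where $\mathfrak b\subseteq(\kappa,\kappa')$ is countable and $\mu_{\kappa'}=\mu$. Assume that $\vec S\restriction\mathfrak b$ is mutually stationary as a system over $\kappa$.*

*Let $M\prec\mathcal H$ satisfy $\vec S,\kappa\in M$ and $|M|=\nu\subseteq M$. Assume one of the following:*

(i) *$\kappa=\nu$ and $M$ is $(\mu,\nu^+)$-covered;*

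(ii) *$\kappa>\nu$, $W(\kappa)$ holds, and $M$ is $(\mu,\kappa)$-covered.*

*Then there is $M'\prec\mathcal H$ of size $\nu$, with $M\subseteq M'$, such that*

(1) *$M'\cap\kappa=M\cap\kappa$;*

(2) *$\sup(M'\cap\theta)\in S_\theta$ for all $\theta\in\mathfrak b\cup\{\kappa'\}$;*

(3) *$M'$ is $(\mu,\kappa')$-covered.*

**Proof.** Take $\langle s_\alpha:\alpha<\kappa'\rangle$ and $C$ in $M$ as in Lemma 2.2. Let $Y$ be the set of all $B\subseteq\kappa'$ such that

(a) $\sup(B\cap\theta)\in S_\theta$ for all $\theta\in\mathfrak b\cup\{\kappa'\}$;

(b) some increasing sequence $\langle\beta_i:i<\mu\rangle$ cofinal in $\sup B$ has $\langle\beta_j:j\le i\rangle\in\{s_\alpha:\alpha\in B\}$ for all $i<\mu$.

**Claim.** *If $\mathcal F$ is a family of at most $\kappa$ functions $(\kappa')^{<\omega}\to\kappa'$, then some $B\in Y$ is closed under $\mathcal F$.*

**Proof of Claim.** Choose $\delta\in S_{\kappa'}\cap C$ closed under $\mathcal F$ and above $\kappa$ and $\sup\mathfrak b$. By the assumption on $\mathfrak b$, there is $X\prec\mathcal H$ such that $\kappa\subseteq X$, the objects $\mathcal F$, $\delta$ and $\langle s_\alpha:\alpha<\kappa'\rangle$ belong to $X$, and $\sup(X\cap\theta)\in S_\theta$ for $\theta\in\mathfrak b$.

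Put $B=X\cap\delta$. Since $\mathcal F\subseteq X$, the set $B$ is closed under $\mathcal F$. The structure $X$ contains a sequence for $\delta$ as in Lemma 2.2. Since $\mu\subseteq X$, the terms of this sequence and the least indices of its initial segments lie in $B$. Thus $\sup B=\delta$, and (a) and (b) hold. $\square$

Let $D$ consist of those subsets of $Y$ which include $\{B\in Y:B\text{ is closed under }\mathcal F\}$ for some such $\mathcal F$. By the claim, $D$ is a $\kappa^+$-complete filter. Clearly $D\in M$.

Choose $B\in\bigcap(D\cap M)$ so that $Z=M[\{B\}]$ satisfies $Z\cap\kappa=M\cap\kappa$. In case (ii), Lemma 3.1 gives such a $B$. In case (i), $\bigcap(D\cap M)$ is nonempty because $|M|=\kappa$, and any member will do because $\kappa\subseteq M$.

Put
$$b=Z\cap B,\qquad M'=M[b].$$
Then $M\subseteq M'\subseteq Z$, which gives $|M'|=\nu$ and (1).

The set $B$ is closed under every function $(\kappa')^{<\omega}\to\kappa'$ in $M$. So Lemma 2.1 gives $M'\cap\kappa'\subseteq B$, and hence $M'\cap\kappa'=b$.

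Let $\theta\in\mathfrak b\cup\{\kappa'\}$. The set $B\cap\theta$ belongs to $Z$ and is closed under successors. By (a) it has a cofinal subset of size at most $\nu$. Such a subset can be found in $Z$, and it is then included in $b$. Therefore $\sup(M'\cap\theta)=\sup(B\cap\theta)\in S_\theta$. This proves (2).

For (3), choose $\langle\beta_i:i<\mu\rangle\in Z$ witnessing (b). For $i<\mu$, the least $\alpha\in B$ with $s_\alpha=\langle\beta_j:j\le i\rangle$ lies in $Z$, hence in $b$. So $\langle\beta_j:j\le i\rangle\in M'$. Let $\langle K_i:i<\mu\rangle$ be a covering sequence for $M$, and define
$$K_i'=\{F(c):F\in K_i\text{ is a function and }c\in\beta_i^{<\omega}\cap\operatorname{dom}F\}.$$
These sets increase with $i$ and have size less than $\kappa'$. Each sequence $\langle K'_j:j\le i\rangle$ is definable from two elements of $M'$, so it is in $M'$. Finally $b\subseteq\sup_i\beta_i$, so $M'=M[b]\subseteq\bigcup_iK_i'$. $\square$

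**Proof of Theorem 3.1.** We use induction on $\sup\mathfrak a$, for all $\nu$ at once. The hypothesis passes to subsystems, and it persists when a subsystem is regarded as a system over a larger cardinal. The empty system is trivial. Fix a large $\chi$ and $p\in H(\chi)$.

*Case 1: $\mathfrak a$ has a largest element $\theta$.* Put $\mathfrak b=\mathfrak a\setminus\{\theta\}$. Since $\mathfrak b$ is countable, $\sup\mathfrak b<\theta$. Choose $K\prec\mathcal H$ of size less than $\theta$ with $p\in K$, such that $\delta=K\cap\theta$ is an ordinal in $S_\theta$ above $\nu$ and $\sup\mathfrak b$.

By induction there is a witness $X'$ for $\mathfrak b$ with $K\in X'$. Put $X=X'\cap K$. Then $X\prec K\prec\mathcal H$ and $|X|=\nu\subseteq X$. We may take $p\in X'$, so that $p\in X$. Below $\delta$ the sets $X$ and $X'$ agree, and $X'\cap\delta$ is cofinal in $\delta$ because $\mathrm{cf}(\delta)\le\nu$. So $X$ is as required.

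*Case 2: $\mathfrak a$ has no largest element.* Then $\lambda=\sup\mathfrak a$ has cofinality $\omega$. Take $\mu$ as in $(*)$, and choose separators $\nu^+<\kappa_1<\kappa_2<\cdots$ as in $(*)$ with limit $\lambda$. Put $\kappa_0=\nu$. If $n\geq1$ and $\kappa_n\notin\mathfrak a$, let $S_{\kappa_n}$ be the set of all ordinals below $\kappa_n$ of cofinality $\mu$. By induction, the system on $\mathfrak b_n=\mathfrak a\cap(\kappa_n,\kappa_{n+1})$ is mutually stationary over $\kappa_n$.

Let $M_0$ be the union of an increasing chain $\langle K_i:i<\mu\rangle$ of elementary substructures of $\mathcal H$ of size $\nu$, with $\langle K_j:j\le i\rangle\in K_{i+1}$. Arrange that $\nu\subseteq K_0$ and that $K_0$ contains $p$, $\langle\kappa_n:n<\omega\rangle$ and the enlarged system. Then $M_0$ is $(\mu,\nu^+)$-covered.

Given $M_n$, apply Lemma 3.2 to $\kappa_n$, $\kappa_{n+1}$ and $\mathfrak b_n$ to get $M_{n+1}$. Case (i) applies when $n=0$, and by clause (3) case (ii) applies afterwards.

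Let $X=\bigcup_nM_n$. By (1), $X\cap\kappa_{n+1}=M_{n+1}\cap\kappa_{n+1}$ for every $n$. So by (2), $\sup(X\cap\theta)\in S_\theta$ for every $\theta\in\mathfrak a$. $\square$

## 4. APPLICATIONS OF SUPERCOMPACT CARDINALS.

**Theorem 4.1.** *If there are infinitely many supercompact cardinals, then in a forcing extension GCH holds below $\aleph_\omega$, $W(\aleph_n)$ holds for all $n\ge1$, and every system on the $\aleph_n$'s is mutually stationary.*

**Theorem 4.2.** *If there is a proper class of supercompact cardinals, then in a class forcing extension every successor cardinal $\kappa$ satisfies $W(\kappa)$ and $2^\kappa=\kappa^+$, and every countable system that uses finitely many cofinalities is mutually stationary.*

**Remark.** The first model is an iterated Lévy collapse like the one in [BN]. The next lemma is the usual lifting argument for such collapses (compare [BN, §2]), stated for our game.

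**Lemma 4.1.** *Let $\kappa$ be regular and uncountable, and let $\Theta>\kappa$ be supercompact. If $\mathrm{Col}(\kappa,{<}\Theta)$ forces that $\dot Q$ is $\Theta$-directed closed, then $\mathrm{Col}(\kappa,{<}\Theta)*\dot Q$ forces $W(\kappa)$.*

**Proof.** Let $G*H$ be generic, so $\Theta=\kappa^+$ in $V[G*H]$. There, let $D$ be a $\Theta$-complete filter on an ordinal $Y$. In $V$, take a $\gamma$-supercompactness embedding $j:V\to N$ with critical point $\Theta$ and $j(\Theta)>\gamma$. Choose $\gamma$ so large that $H(\gamma)$ contains the forcing and a set of names for all subsets of $Y$.

By the absorption theorem for the Lévy collapse [C, §14], the forcing $L=\mathrm{Col}(\kappa,[\Theta,j(\Theta)))$ is equivalent in $N[G]$ to $Q\times L$. So forcing with $L$ over $V[G*H]$ gives a lifting $j:V[G]\to N[G']$ with $H\in N[G']$. In $N[G']$ the set $j[H]$ is directed and has size less than $j(\Theta)$, so it has a lower bound. Forcing with $j(Q)$ below this bound gives a lifting $j:V[G*H]\to N^*$.

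Let $R\in V[G*H]$ be this two-step forcing. It is $\kappa$-closed, because $N[G']$ is closed under sequences of length less than $\kappa$ in the extension by $L$.

The set $j[D]$ belongs to $N^*$, since it is computed from $D$, the generic filters and the restriction of $j$ to a set of at most $\gamma$ names. It has size less than $j(\Theta)$ there, and $j(D)$ is $j(\Theta)$-complete. So there is an $R$-name $\dot y$ for a member of $\bigcap j[D]$.

The second player now builds a descending sequence of conditions $r_\eta\in R$, choosing by a fixed well-ordering. Given $F_\eta$, she takes $r_\eta$ deciding the value $j(F_\eta)(\dot y)<j(\kappa)=\kappa$, and answers with that value.

Let $\xi<\kappa$, and let $T$ be the set of points that agree with her first $\xi$ answers. Since $\xi$ is below the critical point, a lower bound of $\langle r_\eta:\eta<\xi\rangle$ forces $\dot y\in j(T\cap A)$ for every $A\in D$. Hence $T\cap A\ne\emptyset$. $\square$

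**Proof of Theorems 4.1 and 4.2.** Let $\Theta_\alpha$ be the least supercompact cardinal above $\sup_{\beta<\alpha}\Theta_\beta$. Here $\alpha$ ranges over $\omega$ for Theorem 4.1, and over all ordinals for Theorem 4.2.

Iterate with inverse limits at all limit ordinals, using $\mathrm{Col}(\rho_\alpha,{<}\Theta_\alpha)$ at stage $\alpha$. We set $\rho_0=\omega_1$ and $\rho_{\alpha+1}=\Theta_\alpha$. For limit $\alpha$, we let $\rho_\alpha$ be the successor of $\sup_{\beta<\alpha}\Theta_\beta$ in the extension so far.

The forcing before stage $\alpha$ has size less than $\Theta_\alpha$, so it preserves the supercompactness of $\Theta_\alpha$. The forcing after stage $\alpha$ is $\Theta_\alpha$-directed closed. As usual, this increasing closure implies that the class iteration preserves ZFC, and that the power set of any set lies in a set-sized stage.

Hence in the final model $\Theta_\alpha=\rho_\alpha^+=2^{\rho_\alpha}$. Lemma 4.1 gives $W(\rho_\alpha)$. In the class case we apply it to a stage that contains the given filter and all partial plays of its game. The first collapse also forces CH.

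In the first model the $\rho_\alpha$ are the $\aleph_n$ with $n\ge1$. In the second they are all the infinite successor cardinals. Now apply Theorem 3.1 and the first remark after it. $\square$

## 5. PATTERNS THAT DO NOT OCCUR.

Throughout this section $\chi$ is large. We begin with a known observation, which shows that the boundedness in Theorem 4.1 cannot be relaxed to any growth condition.

**Proposition 5.1.** *If $h:\omega\to\omega$ is unbounded, there is $f\le h$, with $f(n)<n$ for $n\ge1$, such that no $X\prec\mathcal H$ has $\mathrm{cf}(X\cap\aleph_n)=\aleph_{f(n)}$ for all large $n$.*

**Proof.** Take such an $f$ that is unbounded and has only even values. A counterexample $X$ has $|X\cap\aleph_\omega|=\aleph_\omega$. Given a large odd $k$, let $n\geq k$ be least with $|X\cap\aleph_n|\ge\aleph_k$. Every $\beta\in X\cap\aleph_n$ has $|X\cap\beta|\le|X\cap\aleph_{n-1}|<\aleph_k$. So $X\cap\aleph_n$ has order type $\omega_k$, and $f(n)=k$, a contradiction. $\square$

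**Theorem 5.1.** *Let $\mu_1<\mu_2<\cdots$ be regular uncountable cardinals. Assume one of the following:*

(i) *for each $n\ge2$ there is $\kappa$ such that $W(\kappa)$ holds and $2^{\mu_{n-1}}\le\kappa<\mu_n$;*

(ii) *each $\mu_n$ is measurable.*

*Let $\tau\ge\sup_n\mu_n$ be a cardinal. Then no $X\prec\mathcal H$ with $\tau\in X$ has $\mathrm{cf}(X\cap\tau^{+n})=\mu_n$ for all $n\ge1$.*

**Remark.** In both models of §4, (i) holds for $\mu_n=\aleph_{2n}$. So in Theorem 3.1 it is not enough to assume that separators are unbounded in $\lambda$.

**Proof.** Suppose $X$ is a counterexample, and put $\theta_n=\tau^{+n}$. By Lemma 2.1 we may assume $\tau\subseteq X$. Choose increasing continuous cofinal maps $c_n:\mu_n\to\sup(X\cap\theta_n)$ whose values at successor ordinals lie in $X$. Let $I_n$ be the set of limit ordinals $i<\mu_n$ with $\mathrm{cf}(i)\notin\{\mu_1,\dots,\mu_{n-1}\}$.

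**Claim 1.** *If $i\in I_n$, then $c_n(i)\in X$.*

Otherwise $\beta=\min\{\alpha\in X:\alpha\geq c_n(i)\}$ is a limit ordinal below $\theta_n$, and $\sup(X\cap\beta)=c_n(i)<\beta$. Since $\tau\subseteq X$, we have $\mathrm{cf}(\beta)=\theta_k$ for some $1\le k<n$. An increasing cofinal map $\theta_k\to\beta$ in $X$ shows that $\mathrm{cf}(i)=\mathrm{cf}(X\cap\theta_k)=\mu_k$. This contradiction proves the claim.

Let $U_n$ be the club filter on $\mu_n$ restricted to cofinality $\omega$ in case (i), and a normal measure on $\mu_n$ in case (ii). In both cases $U_n$ is $\mu_n$-complete and contains $I_n$ and all clubs. Define a $\mu_n$-complete filter $D_n$ on $Y_n=I_n\times I_n$ by
$$A\in D_n\iff\{i:\{i':(i,i')\in A\}\in U_n\}\in U_n .$$
The next claim uses the method of simultaneous games from [LS, Theorem 4.2], in the form found in [F, Lemma 2.2].

**Claim 2.** *Given functions $A_{k,l}:Y_{k+1}\times\dots\times Y_l\to D_k$ for $1\le k<l<\omega$, there are $y_n\in Y_n$ such that $y_k\in A_{k,l}(y_{k+1},\dots,y_l)$ for all $k<l$.*

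In case (i), run a game on each $D_l$ with $l\ge2$, in which the second player follows a winning strategy. Treat the pairs $(k,l)$ in an $\omega$-sequence.

Regard $A_{k,l}$ as a map from $Y_l$ to the set of functions $Y_{k+1}\times\dots\times Y_{l-1}\to D_k$. That set has size at most $2^{\mu_{l-1}}$, so after coding this map is a legal move in the game on $D_l$. The answer is a function with one variable fewer. Treat it in the same way in the game on $D_{l-1}$, and continue until a single set $A^*_{k,l}\in D_k$ remains.

At the end each game has had at most $\omega$ moves. So we can choose $y_n\in\bigcap_{l>n}A^*_{n,l}$ agreeing with all answers in the game on $D_n$. Then $A_{k,l}(y_{k+1},\dots,y_l)=A^*_{k,l}$, and this set contains $y_k$.

In case (ii) each $D_l$ is an ultrafilter and $2^{\mu_{l-1}}<\mu_l$. The same argument works when each answer is the value taken almost everywhere. This proves the claim.

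For $0<\beta<\theta_{n+1}$, let $e^n_\beta:\theta_n\to\beta$ be the $\triangleleft$-least surjection. For $\delta<\theta_n$ define the canonical functions
$$h_n(\beta,\delta)=\operatorname{otp}(e^n_\beta[\delta])<\theta_n,\qquad h_n(0,\delta)=0.$$
If $\alpha<\beta<\theta_{n+1}$, then $h_n(\alpha,\delta)<h_n(\beta,\delta)$ for a club of $\delta<\theta_n$. If $\alpha,\beta\in X$, such a club can be taken in $X$, and it is then unbounded in $\sup(X\cap\theta_n)$. Hence:

$(\dagger)$ For $\alpha<\beta$ in $X\cap\theta_{n+1}$, we have $h_n(\alpha,c_n(i))<h_n(\beta,c_n(i))$ for a club of $i<\mu_n$.

For $y_n=(i,i')\in Y_n$ write $\delta_n=c_n(i)$ and $\gamma_n=c_n(i')$. For $1\le k\le m$, define ordinals depending on $y_k,\dots,y_m$ by
$$\beta^m_m=\gamma_m,\qquad \beta^m_k=h_k(\beta^m_{k+1},\delta_k)\quad(k<m).$$
By Claim 1, $\beta^m_k\in X\cap\theta_k$.

Fix $y_{m+1}$. For each $i\in I_m$, the ordinal $h_m(\gamma_{m+1},c_m(i))$ lies in $X\cap\theta_m$, so it is below $c_m(i')$ for all large $i'$. Thus $\beta^{m+1}_m<\beta^m_m$ for $D_m$-almost all $y_m$.

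Next let $k<m$ and fix $y_{k+1},\dots,y_{m+1}$. By $(\dagger)$, the implication
$$\beta^{m+1}_{k+1}<\beta^m_{k+1}\ \Longrightarrow\ \beta^{m+1}_k<\beta^m_k$$
holds for $D_k$-almost all $y_k$.

By Claim 2, one sequence $\langle y_n:n\ge1\rangle$ meets all these requirements. Downward induction on $k$ then gives $\beta^{m+1}_1<\beta^m_1$ for every $m\ge 1$. This is an infinite descending sequence of ordinals. $\square$

**Theorem 5.2.** *Let $U_0\ne U_1$ be normal measures on $\sigma$, and let $A_0\in U_0$ and $A_1\in U_1$ be disjoint. Put $\mu_0=(2^\sigma)^+$, $\nu=\mu_1=\mu_0^+$ and $\theta_\xi=\nu^{+\xi+1}$. Then no $X\prec\mathcal H$ with $\nu+1\subseteq X$ has $\mathrm{cf}(X\cap\theta_\xi)=\mu_i$ for all $i<2$ and $\xi\in A_i$.*

**Proof.** We first recall a standard fact.

**Claim.** *Let $\mu\in\{\mu_0,\mu_1\}$. Every sequence $\langle f_\alpha:\alpha<\mu\rangle$ of ordinal-valued functions on a set of size at most $\sigma$ has a pointwise nondecreasing subsequence of length $\mu$.*

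For $\alpha$ of cofinality $\sigma^+$, let $g_\alpha(\zeta)$ be the least member of $\{f_\beta(\zeta):\beta<\alpha\}\cup\{\infty\}$ that is at least $f_\alpha(\zeta)$. The values of $g_\alpha$ come from a bounded set of $\beta<\alpha$, and $|\beta|^\sigma<\mu$ for all $\beta<\mu$. So by Fodor's lemma there is a stationary set on which $g_\alpha$ is a fixed function $g$ and $\{\zeta:f_\alpha(\zeta)=g(\zeta)\}$ is a fixed set.

Suppose that $\alpha<\alpha'$ lie in it and $f_\alpha(\zeta)>f_{\alpha'}(\zeta)$. Then $g_{\alpha'}(\zeta)\le f_\alpha(\zeta)\le g_\alpha(\zeta)$, so $f_\alpha(\zeta)=g(\zeta)$. Hence $f_{\alpha'}(\zeta)=g(\zeta)$ too, a contradiction. This proves the claim.

Now suppose $X$ is a counterexample. We may assume that $A_0\cup A_1$ consists of regular uncountable cardinals. For $\xi\in A_i$, Lemma 2.3 gives a club $E_\xi\subseteq\xi$ and a scale $\langle f^\xi_\beta:\beta<\theta_\xi\rangle$ in $\prod_{\zeta\in E_\xi}\theta_\zeta$. Choose both in $X$. By the claim there is a cofinal $I_\xi\subseteq X\cap\theta_\xi$ of order type $\mu_i$ along which the scale is pointwise nondecreasing. Put
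$$r_\xi(\zeta)=\sup\{f^\xi_\beta(\zeta):\beta\in I_\xi\}\qquad(\zeta\in E_\xi).$$

Let $\eta\in A_i$ and $\xi\in A_{1-i}$, with $\eta<\xi$. By elementarity, for each $\beta\in I_\xi$ there are $\gamma(\beta)\in I_\eta$ and $u(\beta)<\eta$ such that $f^\xi_\beta(\zeta)<f^\eta_{\gamma(\beta)}(\zeta)$ for all $\zeta\in E_\xi\cap E_\eta$ above $u(\beta)$.

The cardinals $\mu_0$ and $\mu_1$ are distinct, regular and larger than $\sigma$. So on a cofinal subset of $I_\xi$, the value $u(\beta)$ is constant and $\gamma(\beta)$ is bounded by some $\gamma^*\in I_\eta$. By pointwise monotonicity, $r_\xi\le f^\eta_{\gamma^*}$ on $E_\xi\cap E_\eta$ above that constant. Also $f^\eta_{\gamma^*}<r_\eta$ on a tail of $E_\eta$. So there is $t(\eta,\xi)<\eta$ such that
$$r_\xi(\zeta)<r_\eta(\zeta)\quad\text{for all }\zeta\in E_\xi\cap E_\eta\text{ above }t(\eta,\xi).$$

For $\eta\in A_i$, completeness gives a set $B_\eta\in U_{1-i}$, included in $A_{1-i}\setminus(\eta+1)$, on which $t(\eta,\cdot)$ has a constant value $t(\eta)<\eta$. By normality, $t(\eta)$ has a constant value $t_i$ on some $A_i'\subseteq A_i$ in $U_i$.

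Also by normality, the set of $\zeta$ that lie in $E_\xi$ for $U_i$-almost all $\xi$ is club in $\sigma$. Fix $\zeta>t_0,t_1$ in both of these clubs, and shrink the $A'_i$ so that $\zeta\in E_\xi$ for all $\xi\in A_0'\cup A_1'$.

Choose $\eta_0<\eta_1<\cdots$ alternately from $A'_0$ and $A'_1$, with $\eta_{k+1}\in B_{\eta_k}$. Then $r_{\eta_0}(\zeta)>r_{\eta_1}(\zeta)>\cdots$, which is impossible. $\square$

**Concluding Remarks.** Theorem 4.1 settles the consistency question for all bounded patterns on the $\aleph_n$'s. The following questions are not decided here.

$(*)_1$ What is the exact consistency strength of that statement? It lies between $0^\P$ [A] and infinitely many supercompact cardinals.

$(*)_2$ Can Theorem 4.2 hold for systems of size $\aleph_1$? Theorem 5.2 gives a counterexample only of measurable size.

$(*)_3$ Does ZFC alone prove that some system is not mutually stationary?
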